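\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\title[Extending sections for Calabi--Yau varieties]{The trace map of Frobenius and extending sections for Calabi--Yau varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14F17, 14J32, 13A35.}
\keywords{Kodaira vanishing, Calabi--Yau variety, extension theorem, positive characteristic}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\MO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{step}{Step}
\newtheorem{nasi}[thm]{}

\begin{document}

\begin{abstract}
In every positive characteristic, we construct smooth projective varieties with trivial canonical bundle on which Kodaira vanishing fails in all intermediate degrees. On these varieties, the trace map of Frobenius fails to be surjective, and adjoint sections fail to extend, for high multiples of an ample divisor.
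\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Let $X$ be a smooth projective variety, $S$ a smooth prime divisor and $B$ an ample Cartier divisor with $K_X+S+B$ nef. Over $\mathbb C$, Kodaira vanishing shows that the restriction map
$$H^0(X,m(K_X+S+B))\to H^0(S,m(K_S+B|_S))\leqno(*)$$
is onto for all $m\geq1$. In characteristic $p>0$, Tanaka \cite{Tanaka} replaced the vanishing theorem by the trace map
$$\Tr^e_X(L):H^0(X,K_X+p^eL)\to H^0(X,K_X+L).$$
Applying it on $S$, he proved that $(*)$ is onto for $m\gg0$ when $\dim X=3$ and $\kappa(S,K_S+B|_S)\neq0$.

Varieties with numerically trivial canonical divisor are the first place where one would hope to keep the vanishing theorem itself. It holds for such surfaces (see \cite{Mukai}), for abelian varieties, and for all smooth projective $F$-split varieties \cite{MR}.

\begin{ques}\label{question}
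Does Kodaira vanishing hold on smooth projective varieties with $K_X\equiv0$, at least outside finitely many characteristics? If not, does it hold for $mA$, where $A$ is ample, once $m$ exceeds a linear function of the dimension, as in Fujita's conjecture?
\end{ques}

We show that both answers are negative. In the four theorems below, $k$ is an arbitrary algebraically closed field of characteristic $p>0$.

\begin{thm}[cf. Theorem~\ref{CY}]\label{0CY}
Let $q=p^e$ with $e\geq1$, and let $n=2q^2-q-1$. Then there exist a smooth projective simply connected $n$-fold $X$ over $k$ of Picard number one with $\omega_X\simeq\MO_X$, an ample Cartier divisor $A$, and integers $0<W_1<\cdots<W_n$ with the following properties.
\begin{enumerate}
\item $H^j(X,-W_jA)\neq0$ for every $0<j<n$.
\item The trace map $\Tr^e_X(W_nA)$ is not surjective.
\item $W_{n-1}\geq n(n-2)/5$.
\end{enumerate}
\end{thm}

Thus, even for a fixed $p$, a bound for effective Serre vanishing on these varieties has to grow at least quadratically with the dimension. The same is true for the surjectivity of the trace map.

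If we allow $K_X$ to be a torsion class, then the dimension can be taken linear in $p$.

\begin{thm}[cf. Theorem~\ref{linear}]\label{0linear}
For every $n\geq3$, there exist a smooth projective $n$-fold $X$ over $k$ of Picard number one and an ample Cartier divisor $A$ such that
$$K_X\equiv(3p-3-n)A\quad\text{and}\quad H^1(X,-A)\neq0.$$
In particular, $K_X\equiv0$ for $n=3(p-1)$, and $X$ is Fano for $n>3(p-1)$.
\end{thm}

This order of growth is optimal. Indeed, if $-K_X$ is nef and $H^1(X,-A)\neq0$ for an ample $A$, then $\dim X\geq(p-1)/2$ by \cite[Theorem~II.6.2]{Kollar}.

For the extension problem, we obtain the following.

\begin{thm}[cf. Theorem~\ref{extension}]\label{0extension}
For every $m\geq1$, there exist a smooth projective variety $X$ over $k$ with $\omega_X\simeq\MO_X$, a smooth prime divisor $S$ and an ample Cartier divisor $B$ such that $K_X+S+B$ is ample and $(*)$ is not surjective.
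\end{thm}

Ekedahl \cite{Ekedahl} proved that $H^1(X,mK_X)=0$ for minimal surfaces of general type whenever $m\geq2$ and $p>2$. Our construction shows that in higher dimension no lower bound on $p$ gives this vanishing, even if the bound depends on the dimension.

\begin{thm}[cf. Theorem~\ref{pluri}]\label{0pluri}
For every $m\geq2$, there exists a smooth projective variety $X$ over $k$ of dimension $8m-7$ such that $K_X$ is ample and $H^1(X,mK_X)\neq0$.
\end{thm}

The idea of the proofs is as follows. We let $\alpha_q$ act on the affine cone over $\PP^N$ non-linearly, so that the group parameter has negative degree. The quotient $Z$ of $\PP^N$ is smooth outside finitely many points, and $X$ is a hypersurface, or a complete intersection, in $Z$ that avoids them. The intermediate cohomology of line bundles on $X$ is then group cohomology. In particular, the classes in $H^j(\alpha_q,k)$ appear in negative twists. The main point is that a smooth hypersurface exists in a degree \emph{independent of $N$}. We can therefore adjust $K_X$ by varying $N$.

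\begin{rem}
These results are all negative, and we obtain no new extension theorem. In Theorem~\ref{0CY} the dimension grows with $p$. We do not settle whether Kodaira vanishing holds for $K_X\equiv0$ when $p$ is large compared with $\dim X$. We also do not assert that $H^j(X,\MO_X)=0$ for $0<j<n$.
\end{rem}

\begin{nasi}[Overview of contents]
Section~1 fixes the notation. Section~2 studies quotients of projective space by infinitesimal flows. Section~3 computes cohomology on complete intersections in these quotients. Section~4 treats two explicit flows, and Section~5 derives the four theorems from them.
\end{nasi}

\begin{nasi}[Overview of related literature]
{\em Failure of Kodaira vanishing}.
The first smooth counterexamples are due to Raynaud \cite{Raynaud}; see also \cite{Mukai} and \cite{LR}. Fano counterexamples appear in \cite{LR} and \cite{Kovacs} for $p=2$. The closest earlier result is that of Totaro \cite{Totaro1}, who found Fano counterexamples for every $p$, with dimension linear in $p$, among homogeneous spaces with non-reduced stabilizers. An irregular Fano fourfold is constructed in \cite{WW}. For positive results on $K$-trivial threefolds and on quasi-$F$-split varieties, see \cite{BBK} and \cite{Petrov} respectively.

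{\em Origin of the ingredients}.
Avoiding the bad locus of a quotient by hypersurface sections is the method of Godeaux and Serre \cite{Serre}. Detecting local cohomology of invariant rings through group cohomology is also known; see \cite{Fogarty} and \cite{BBK}. For $q=p$, our two flows come from the vector fields $\sum x_i^2\partial_i$ and $\sum x_i^p\partial_i$. The first is the leading term of the kind of wild $\mathbb Z/p$-action used in \cite{Totaro2}. The second was used by Hirokado \cite{Hirokado} for $p=N=3$. He resolves the singular points of the quotient, whereas we avoid them.
\end{nasi}

\section{Notation}

The ground field $k$ is algebraically closed of characteristic $p>0$, and $q=p^e$ with $e\geq1$. Line bundles are often written additively. Simple connectedness refers to the \'etale fundamental group. We set
$$Q:=k[x_0,\dots,x_N],\qquad T:=k[x_0^q,\dots,x_N^q],\qquad \PP^N=\Proj Q.$$
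Functions on a smooth variety are \emph{coordinates} at a closed point if their differentials form a basis of the cotangent space there.

For a smooth projective $n$-fold $X$, the map $\Tr_X^e(L)$ is Serre dual to the Frobenius pullback
$$H^n(X,-L)\to H^n(X,-qL).$$
Hence the former is surjective if and only if the latter is injective.

\section{Quotients by infinitesimal flows}

In this section, we describe the quotient on the locus where the action is free.

\begin{dfn}
Let $a$ be a positive integer. A \emph{flow of order $q$ and weight $a$} is a $k$-algebra homomorphism
$$\sigma=\sigma_\tau:Q\to Q[\tau]/(\tau^q),\qquad \sigma(g)=\sum_{j=0}^{q-1}D_j(g)\tau^j,$$
such that $D_0={\rm id}$, each $D_j$ raises degrees by $ja$, and $\sigma_{\tau'}\circ\sigma_\tau=\sigma_{\tau+\tau'}$. If we put $D_j:=0$ for $j\geq q$, the last condition reads
$$D_iD_j=\binom{i+j}{i}D_{i+j}.$$
We set $R:=\{g\in Q\mid\sigma(g)=g\}$ and $Z:=\Proj R$.
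\end{dfn}

The maps $D_j$ are $R$-linear. Since $\tau^q=0$, we have $T\subset R\subset Q$. This gives finite universal homeomorphisms
$$\PP^N\xrightarrow{\ \pi\ }Z\xrightarrow{\ \rho\ }\Proj T.$$
For a homogeneous $f\in T$, the flow extends to $Q_f$, with ring of invariants $R_f$.

Put $\delta_i:=D_{p^i}$ for $0\leq i<e$. By Lucas' theorem, these operators commute and satisfy $\delta_i^p=0$. Moreover,
$$\prod_i\delta_i^{j_i}=\Big(\prod_i j_i!\Big)D_j\qquad\text{for } j=\sum j_ip^i,\quad 0\leq j_i<p.$$
Thus $Q$ is a module over
$$\Lambda:=k[\delta_0,\dots,\delta_{e-1}]/(\delta_0^p,\dots,\delta_{e-1}^p),$$
and $R$ is the common kernel of the $\delta_i$.

\begin{dfn}\label{free}
A point $P\in\PP^N$ is \emph{free} if there exist
\begin{enumerate}
\item a homogeneous $f\in T$ of positive degree with $f(P)\neq0$,
\item a unit $u\in R_f$ of degree one, and
\item an element $z\in Q_f$ of degree $-a$ with $\sigma(z)=z+\tau$.
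\end{enumerate}
The images of the free points form an open subset $Z^\circ\subset Z$.
\end{dfn}

\begin{lem}\label{local}
Let $f,u,z$ be as in Definition~\ref{free}.
\begin{enumerate}
\item $Q_f$ is a free $R_f$-module with basis $1,z,\dots,z^{q-1}$. It is a free $R_f\otimes_k\Lambda$-module with basis $z^{q-1}$.
\item $Z^\circ$ is smooth, and $\pi$ is flat of degree $q$ over $Z^\circ$.
\item Over $Z^\circ$, the sheaf $\MO_Z(1)$ is invertible, $\MO_Z(m)=\MO_Z(1)^{\otimes m}$, and $\pi^*\MO_Z(m)=\MO_{\PP^N}(m)$.
\item Over $Z^\circ$, we have $\pi^*\omega_Z\simeq\MO_{\PP^N}((q-1)a-N-1)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $0\neq g\in Q_f$, let $l$ be the degree of $\sigma(g)$ in $\tau$. Then $D_iD_l(g)=0$ for all $i>0$, so $D_l(g)\in R_f$. The element $g-D_l(g)z^l$ is zero or has smaller $l$. By induction, the $z^j$ generate $Q_f$.

Suppose that $r_0,\dots,r_l\in R_f$ with $r_l\neq0$ and $l<q$. Then $D_l(\sum r_jz^j)=r_l$, so the $z^j$ are independent. The second assertion follows from
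$$D_j(z^{q-1})=\binom{q-1}{j}z^{q-1-j}=(-1)^jz^{q-1-j}.$$

(2), (3) We have $R_f=(R_f)_0[u^{\pm1}]$ and $Q_f=(Q_f)_0[u^{\pm1}]$, which gives (3). By (1), the ring $(Q_f)_0$ is free over $(R_f)_0$ with basis $(zu^a)^j$, $0\leq j<q$. Regularity descends along faithfully flat maps, so (2) holds.

(4) For $0\leq i,j<q$, the element $D_{q-1}(z^{i+j})$ equals $1$ if $i+j=q-1$ and $0$ otherwise. Hence the pairing
$$\pi_*\MO_{\PP^N}\times\pi_*\MO_{\PP^N}(-(q-1)a)\to\MO_Z,\qquad(g,g')\mapsto D_{q-1}(gg')$$
is perfect over $Z^\circ$. The relative dualizing sheaf of $\pi$ is therefore $\MO(-(q-1)a)$ there, and (4) follows.
\end{proof}

\begin{lem}\label{coordinates}
Let $P$ be a free closed point, and let $v,s_2,\dots,s_N$ be coordinates of $\PP^N$ at $P$. If the $s_j$ are invariant, then $v^q,s_2,\dots,s_N$ are coordinates of $Z$ at $\pi(P)$.
\end{lem}

\begin{proof}
After subtracting constants, we may assume that all these functions vanish at $P$. Let $I:=(v^q,s_2,\dots,s_N)\subset\MO_{Z,\pi(P)}$. The ideal $I\MO_{\PP^N,P}$ has colength $q$, and $\MO_{\PP^N,P}$ is free of rank $q$ over $\MO_{Z,\pi(P)}$. Thus $I$ has colength one.
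\end{proof}

\begin{rem}\label{bertini}
We call a degree $d$ \emph{good} if $R_d\to\MO_Z(d)\otimes\MO_Z/\mathfrak m_P^2$ is surjective for every closed point $P\in Z^\circ$. For this, it is enough to find at each such $P$ coordinates of the form $G/G'$, with $G,G'\in R_d$ and $G'(P)\neq0$. The denominators need not be the same.

Let $d$ be good and let $V\subset Z^\circ$ be a smooth subvariety. For $G\in R_d$, vanishing to order two along $V$ at a given point is a condition of codimension $\dim V+1$. Hence a general $G$ cuts out a smooth divisor on $V$.
\end{rem}

\section{Cohomology and the trace map}

We keep the notation of Section~2. Define
$$w(2l):=lp,\qquad w(2l+1):=lp+1,\qquad W_j:=ap^{e-1}w(j).$$
The function $w$ is strictly increasing and satisfies $w(i)+w(j)\leq w(i+j)$. Note also that
\begin{equation}\label{growth}
W_j\geq aq(j-1)/2.
\end{equation}

\begin{prop}\label{cohomology}
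Let $G_1,\dots,G_c\in R$ be homogeneous of positive degrees $d_1,\dots,d_c$. Assume that the subscheme $X\subset Z$ which they define is contained in $Z^\circ$ and is smooth of dimension $n=N-c\geq3$. Set $A:=\MO_Z(1)|_X$. Then the following hold.
\begin{enumerate}
\item $X$ is connected, simply connected and of Picard number one. The divisor $A$ is ample, and
$$K_X\equiv\Big((q-1)a+\sum d_i-N-1\Big)A.$$
\item For $0<j<n$, we have $H^j(X,-W_jA)\neq0$, and $H^j(X,-lA)=0$ for all $l>W_j$.
\item $\Tr_X^e(W_nA)$ is not surjective.
\end{enumerate}
\end{prop}

\begin{proof}
\setcounter{step}{0}
Let $Y:=X\times_Z\PP^N$. This is the complete intersection in $\PP^N$ defined by the $G_i$. We do not need to know that it is reduced.

\begin{step}
We prove (1).

By \cite[Expos\'e~XII, Corollaires~3.5 and~3.7]{SGA2}, the scheme $Y$ is connected and simply connected, and $\Pic Y=\mathbb Z\cdot\MO_Y(1)$. Since $\pi:Y\to X$ is a finite universal homeomorphism, $X$ is connected and simply connected, and $A$ is ample.

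The $q$-th power map factors as
\begin{equation}\label{factor}
\MO_X(m)\to\pi_*\MO_Y(m)\to F^e_*\MO_X(qm).
\end{equation}
In particular, $F^e_X$ factors through $\pi$, so the kernel of $\Pic X\to\Pic Y$ is killed by $q$. Hence the Picard number of $X$ is one. The formula for $K_X$ follows from Lemma~\ref{local}(4) and adjunction.
\end{step}

\begin{step}
We construct a resolution of $\MO_X(m)$.

Let $\Lambda_i:=k[\delta_i]/(\delta_i^p)$. The complex
$$\Lambda_i\xrightarrow{\delta_i}\Lambda_i\xrightarrow{\delta_i^{p-1}}\Lambda_i\xrightarrow{\delta_i}\Lambda_i\xrightarrow{\delta_i^{p-1}}\cdots$$
has cohomology only in degree zero. Let $E^\bullet$ be the tensor product over $k$ of these $e$ complexes. It is a complex of free $\Lambda$-modules, again with cohomology only in degree zero. The term $E^j$ has one summand $\Lambda$ for each $J=(j_0,\dots,j_{e-1})\in\mathbb Z_{\geq0}^e$ with $|J|=j$.

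The $G_i$ are invariant, so $\Lambda$ acts on $\bigoplus_m\pi_*\MO_Y(m)$, and $\delta_i$ has degree $p^ia$. Tensor this module with $E^\bullet$ over $\Lambda$ and take graded pieces. We obtain complexes of $\MO_X$-modules $\mathcal C^\bullet(m)$ with
$$\mathcal C^j(m)=\bigoplus_{|J|=j}\pi_*\MO_Y(m+\wt J),\qquad\wt J:=a\sum_ip^iw(j_i).$$
By Lemma~\ref{local}(1), the module $Q_f/(G_1,\dots,G_c)$ is free of rank one over $(R_f/(G_1,\dots,G_c))\otimes_k\Lambda$. Therefore
$$0\to\MO_X(m)\to\mathcal C^0(m)\to\mathcal C^1(m)\to\cdots$$
is exact.
\end{step}

\begin{step}
We prove (2).

As $Y$ is a complete intersection, $H^b(Y,\MO_Y(l))=0$ for $0<b<n$ and all $l$. Consider the spectral sequence
$$E_1^{j,b}=H^b(X,\mathcal C^j(m))\Rightarrow H^{j+b}(X,\MO_X(m)).$$
Only the rows $b=0$ and $b=n$ are nonzero. Hence the edge map
$$\varepsilon_j:H^j(\Gamma(X,\mathcal C^\bullet(m)))\to H^j(X,\MO_X(m))$$
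is bijective for $j<n$ and injective for $j=n$.

By the superadditivity of $w$, we have $\wt J\leq W_{|J|}$, with equality for $J=(0,\dots,0,j)$. Moreover, $H^0(Y,\MO_Y(l))=0$ for $l<0$. Thus $\Gamma(X,\mathcal C^j(m))=0$ for $m<-W_j$. This gives the vanishing in (2).

Now let $1\leq j\leq n$ and $m=-W_j$. Then $\Gamma(X,\mathcal C^{j-1}(m))=0$, because $W_{j-1}<W_j$. The constant section $1$ in the summand $J=(0,\dots,0,j)$ is killed by every $\delta_i$. So it is a cocycle, and it is not a coboundary. Its image under $\varepsilon_j$ is a nonzero class
$$\gamma_j\in H^j(X,-W_jA).$$
\end{step}

\begin{step}
We prove (3).

Let $m=-W_n$. Pullback by $\pi$ is induced by the projection of $\mathcal C^\bullet(m)$ onto $\mathcal C^0(m)$. The class $\gamma_n$ comes from the subcomplex $\mathcal C^{\geq n}(m)$, so $\pi^*\gamma_n=0$. By (\ref{factor}), the class $\gamma_n$ is killed by $F^e$. The assertion follows from Serre duality.\qedhere
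\end{step}
\end{proof}

\section{Two explicit flows}

In this section, we exhibit flows with finitely many non-free points and with a good degree that does not depend on $N$.

\begin{prop}\label{flow1}
The formula $\sigma(x_i)=x_i/(1+\tau x_i)$ defines a flow of order $q$ and weight one. For this flow, $Z\setminus Z^\circ$ is finite, and the degree $2q$ is good.
\end{prop}

\begin{proof}
Put $y_i:=1/x_i$. Then $\sigma(y_i)=y_i+\tau$, so $\sigma$ is a flow. Let $\Sigma$ be the finite set of points whose nonzero coordinates are all equal.

No point of $\Sigma$ is free. Indeed, represent it by a vector $x$ with entries in $\{0,1\}$. The flow sends $x$ to $(1+\tau)^{-1}x$, so an invariant of degree one that is regular at $x$ vanishes there.

Let $P\notin\Sigma$ be a closed point. After renumbering, $f:=(x_0x_1(x_0-x_1))^q$ does not vanish at $P$. The elements $u:=1/(y_0-y_1)$ and $z:=y_0$ show that $P$ is free.

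For each $j\geq2$, choose $i\in\{0,1\}$ such that $x_i-x_j$ does not vanish at $P$, and set
$$s_j:=\frac{y_0-y_1}{y_j-y_i}=(y_0-y_1)\frac{x_ix_j}{x_i-x_j}.$$
This is an invariant of degree zero which is regular at $P$. For fixed $x_0$ and $x_1$, it is a M\"obius transformation of $x_j$. Hence $v:=x_1/x_0$ and $s_2,\dots,s_N$ are coordinates at $P$. By Lemma~\ref{coordinates}, the functions $v^q,s_2,\dots,s_N$ are coordinates on $Z$.

We have $v^q=x_0^qx_1^q/x_0^{2q}$. For $b=0,1$, consider
$$H_b:=(x_0x_1x_j)^q(y_0-y_1)^b(y_j-y_i)^{q-b}.$$
Each of $y_0,y_1,y_j$ occurs with exponent at most $q$, so $H_b$ is a polynomial. It is invariant of degree $2q$. Finally, $H_0=x_{1-i}^q(x_i-x_j)^q$ does not vanish at $P$, and $s_j=H_1/H_0$. We conclude by Remark~\ref{bertini}.
\end{proof}

\begin{prop}\label{flow2}
The formula $\sigma(x_i)=x_i+\tau x_i^q$ defines a flow of order $q$ and weight $q-1$ with the following properties.
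\begin{enumerate}
\item $Z\setminus Z^\circ$ is finite.
\item Every degree $d\geq q(q+1)$ is good.
\item $\omega_{Z^\circ}\simeq\MO_{Z^\circ}((q-1)^2-N-1)$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $\sigma(x_i^q)=x_i^q$, the map $\sigma$ is a flow. The polynomials
$$c_{ij}:=x_i^qx_j-x_ix_j^q$$
are invariant of degree $q+1$. Their common zeros are the points of $\PP^N(\mathbb F_q)$.

(1) The flow multiplies a vector with entries in $\mathbb F_q$ by $1+\t$\kern0pt, where $\t:=\tau$. As in the previous proof, the $\mathbb F_q$-points are therefore not free. At any other closed point $P$, we may assume that $c_{01}(P)\neq0$. Then $P$ is free, with
$$f:=c_{01}^q,\qquad u:=c_{01}/x_0^q,\qquad z:=x_0/x_0^q.$$

(2) Put $v_j:=x_j/x_0$. For $j\geq2$, the function
$$s_j:=\frac{c_{0j}}{c_{01}}=\frac{v_j-v_j^q}{v_1-v_1^q}$$
is invariant. Modulo $dv_1$, its differential is a unit times $dv_j$. By Lemma~\ref{coordinates}, the functions $v_1^q,s_2,\dots,s_N$ are coordinates on $Z$ at $\pi(P)$.

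Every integer $\geq q(q-1)$ lies in the semigroup generated by $q$ and $q+1$. So if $d>q(q+1)$, we can write $d=\alpha q+\beta(q+1)$ with $\alpha,\beta\geq1$. For $G':=x_0^{\alpha q}c_{01}^\beta$, the elements $G'$, $G'v_1^q$ and $G's_j$ lie in $R_d$. If $d=q(q+1)$, we use instead
$$v_1^q=\frac{x_1^qx_0^{q^2}}{x_0^{q^2+q}},\qquad s_j=\frac{c_{0j}c_{01}^{q-1}}{c_{01}^q}.$$

(3) The ring $Q$ is free over $T$, with basis the monomials $x^I$ whose exponents are all less than $q$. Let $\Phi:Q\to T$ be the coefficient of $(x_0\cdots x_N)^{q-1}$. This is the homogeneous form of the trace map of Frobenius. It generates $\operatorname{Hom}_T(Q,T)$ as a $Q$-module, and it has degree $-(q-1)(N+1)$.

The canonical sheaf of $\Proj T$ is associated with $T(-q(N+1))$. By duality for $\rho$, we have $\rho_*\omega_Z=\mathcal Hom(\rho_*\MO_Z,\omega_{\Proj T})$. We thus obtain an $\MO_Z$-linear map
$$\psi:\pi_*\MO_{\PP^N}(-N-1)\to\omega_Z,\qquad g\mapsto(r\mapsto\Phi(gr)).$$
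Over $Z^\circ$, the sheaf $\MO_Z$ is locally a direct summand of $\pi_*\MO_{\PP^N}$, so $\psi$ is surjective there. By Lemma~\ref{local}(1), so is
$$D_{q-1}:\pi_*\MO_{\PP^N}(-N-1)\to\MO_Z((q-1)^2-N-1).$$

We claim that $\Phi\circ D_l=0$ for $l>0$. Both maps are $T$-linear, so we check this on a basis monomial $x^I$. Expand
$$\sigma(x^I)=\prod_i(x_i+\tau x_i^q)^{I_i}.$$
Any term with a positive power of $\tau$ is a $T$-multiple of a basis monomial in which some exponent has been lowered. That exponent is less than $q-1$, which proves the claim.

Locally, the kernel of $D_{q-1}$ consists of sums of elements $rz^j$ with $r\in R_f$ and $j<q-1$. We have
$$rz^j=\pm D_{q-1-j}(rz^{q-1}).$$
By the claim, $\psi$ vanishes on this kernel. Hence $\psi$ induces a surjection $\MO_{Z^\circ}((q-1)^2-N-1)\to\omega_{Z^\circ}$. A surjection between invertible sheaves is an isomorphism.
\end{proof}

\begin{rem}\label{cut}
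Let $d=2q$ for the first flow, and $d=q(q+1)$ for the second. Since $q$ divides $d$, the space $R_d$ contains all the $x_i^d$, so it has no base points on $Z$. A general member therefore misses the finite set $Z\setminus Z^\circ$. It is smooth by Remark~\ref{bertini}.
\end{rem}

\section{Main theorems}

\begin{thm}\label{CY}
Consider the flow of Proposition~\ref{flow2} with $N=2q^2-q$. Let $X\subset Z$ be defined by a general element of $R_{q(q+1)}$, and let $A:=\MO_Z(1)|_X$. Then $X$, $A$ and the integers $W_j$ of Section~3 satisfy the conclusions of Theorem~\ref{0CY}.
\end{thm}

\begin{proof}
By Remark~\ref{cut}, $X$ is smooth of dimension $n=2q^2-q-1\geq5$ and lies in $Z^\circ$. Proposition~\ref{flow2}(3) and adjunction give
$$\omega_X\simeq\MO_X\big((q-1)^2+q(q+1)-N-1\big)=\MO_X.$$
Since $n=(2q+1)(q-1)$, we have $q(q-1)=nq/(2q+1)\geq2n/5$. By (\ref{growth}),
$$W_{n-1}\geq q(q-1)(n-2)/2\geq n(n-2)/5.$$
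The remaining assertions are contained in Proposition~\ref{cohomology}.
\end{proof}

\begin{thm}\label{linear}
Let $n\geq3$. Consider the flow of Proposition~\ref{flow1} with $q=p$ and $N=n+1$. Let $X\subset Z$ be defined by a general element of $R_{2p}$, and let $A:=\MO_Z(1)|_X$. Then $X$ and $A$ satisfy the conclusions of Theorem~\ref{0linear}.
\end{thm}

\begin{proof}
By Remark~\ref{cut}, we can apply Proposition~\ref{cohomology}. Here $W_1=1$ and $(p-1)+2p-N-1=3p-3-n$.
\end{proof}

\begin{thm}\label{extension}
Let $X$ be as in Theorem~\ref{CY}, and let $m$ be a positive integer such that
\begin{equation}\label{range}
(m-1)(q^2+q+m)<W_{n-1}.
\end{equation}
Then there exist a smooth ample prime divisor $S$ and an ample Cartier divisor $B$ on $X$ for which $(*)$ is not surjective. For fixed $m$ and $p$, the inequality {\rm(\ref{range})} holds for all large $e$.
\end{thm}

\begin{proof}
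Write $W:=W_{n-1}$. Choose $d$ with $q^2+q\leq d<q^2+q+m$ such that $m$ divides $W+d$. By Proposition~\ref{flow2}(2) and Remark~\ref{bertini}, there is a smooth divisor $S\in|dA|$. It is ample, hence connected. By (\ref{range}), the divisor
$$B:=\Big(\frac{W+d}{m}-d\Big)A$$
is ample, and $m(K_X+S+B)\sim(W+d)A$. The cokernel of $(*)$ is therefore the kernel of
$$H^1(X,WA)\to H^1(X,(W+d)A).$$
Since $\omega_X\simeq\MO_X$, the source and the target are dual to $H^{n-1}(X,-WA)$ and $H^{n-1}(X,-(W+d)A)$ respectively. By Proposition~\ref{cohomology}(2), the source is nonzero and the target is zero.

The last assertion holds because $W\geq n(n-2)/5$ and $n=2q^2-q-1$.
\end{proof}

\begin{thm}\label{pluri}
Let $m\geq2$ and $n:=8m-7$. Consider the flow of Proposition~\ref{flow2} with $q=p$ and $N=n+2$. Let $X\subset Z$ be defined by general elements of $R$ of degrees
$$d_1:=p(p+1),\qquad d_2:=2p^2-3p+2+n.$$
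Then $X$ is a smooth projective $n$-fold, $K_X$ is ample, and $H^1(X,mK_X)\neq0$.
\end{thm}

\begin{proof}
We have $d_2-d_1=(p-2)^2+n-2>0$, so $d_2$ is good. By Remarks~\ref{cut} and~\ref{bertini}, Proposition~\ref{cohomology} applies to $X$. Proposition~\ref{flow2}(3) gives
$$K_X\sim\big((p-1)^2+d_1+d_2-n-3\big)A=4p(p-1)A,$$
which is ample. Since $n-1=8(m-1)$, we have $W_{n-1}=4(m-1)p(p-1)$. Hence $H^1(X,mK_X)$ is dual to
$$H^{n-1}(X,-(m-1)K_X)=H^{n-1}(X,-W_{n-1}A),$$
and this group is nonzero by Proposition~\ref{cohomology}(2).
\end{proof}

\begin{thebibliography}{SGA2}

\bibitem[BBK]{BBK} J.~Baudin, F.~Bernasconi, T.~Kawakami, \emph{The Frobenius-stable version of the Grauert--Riemenschneider vanishing theorem fails}, arXiv:2312.13456.

\bibitem[E]{Ekedahl} T.~Ekedahl, \emph{Canonical models of surfaces of general type in positive characteristic}, Publ. Math. IH\'ES \textbf{67} (1988), 97--144.

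\bibitem[F]{Fogarty} J.~Fogarty, \emph{On the depth of local rings of invariants of cyclic groups}, Proc. Amer. Math. Soc. \textbf{83} (1981).

\bibitem[H]{Hirokado} M.~Hirokado, \emph{A non-liftable Calabi--Yau threefold in characteristic $3$}, Tohoku Math. J. \textbf{51} (1999).

\bibitem[Kol]{Kollar} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[Kov]{Kovacs} S.~J.~Kov\'acs, \emph{Non-Cohen--Macaulay canonical singularities}, in: Local and global methods in algebraic geometry, Contemp. Math. \textbf{712} (2018).

\bibitem[LR]{LR} N.~Lauritzen, A.~P.~Rao, \emph{Elementary counterexamples to Kodaira vanishing in prime characteristic}, Proc. Indian Acad. Sci. Math. Sci. \textbf{107} (1997).

\bibitem[MR]{MR} V.~B.~Mehta, A.~Ramanathan, \emph{Frobenius splitting and cohomology vanishing for Schubert varieties}, Ann. of Math. \textbf{122} (1985), 27--40.

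\bibitem[M]{Mukai} S.~Mukai, \emph{Counterexamples to Kodaira's vanishing and Yau's inequality in positive characteristics}, Kyoto J. Math. \textbf{53} (2013).

\bibitem[P]{Petrov} A.~Petrov, \emph{Decomposition of de Rham complex for quasi-$F$-split varieties}, arXiv:2502.13356.

\bibitem[R]{Raynaud} M.~Raynaud, \emph{Contre-exemple au ``vanishing theorem'' en caract\'eristique $p>0$}, in: C.~P.~Ramanujam---a tribute, Springer, 1978, 273--278.

\bibitem[S]{Serre} J.-P.~Serre, \emph{Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$}, Symposium internacional de topolog\'ia algebraica, Mexico, 1958.

\bibitem[SGA2]{SGA2} A.~Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, 1968.

\bibitem[Ta]{Tanaka} H.~Tanaka, \emph{The trace map of Frobenius and extending sections for threefolds}, Michigan Math. J. \textbf{64} (2015).

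\bibitem[To1]{Totaro1} B.~Totaro, \emph{The failure of Kodaira vanishing for Fano varieties, and terminal singularities that are not Cohen--Macaulay}, J. Algebraic Geom. \textbf{28} (2019).

\bibitem[To2]{Totaro2} B.~Totaro, \emph{Terminal $3$-folds that are not Cohen--Macaulay}, preprint, 2024.

\bibitem[WW]{WW} J.~Waldron, J.~Witaszek, \emph{An irregular smooth Fano fourfold in positive characteristic}, arXiv:2609.29924.

\end{thebibliography}
\end{document}
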